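\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{fullpage}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{The complex Bishop--Phelps theorem is equivalent to the Radon--Nikod\'ym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract.}

\medskip

We show that every complex Banach space $X$ without the Radon--Nikod\'ym property contains a bounded closed convex set $K$ with non-empty interior such that
$$|F(x)|<\sup_{y\in K}|F(y)| \quad\text{for all } x\in K \text{ and all non-zero } F\in X^*.$$
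Hence the complex version of the Bishop--Phelps theorem holds exactly in the spaces with the Radon--Nikod\'ym property. In particular it fails in $L^1[0,1]$.

\section{Introduction}

A long-standing problem about convex sets is to determine the complex Banach spaces $X$ in which the Bishop--Phelps theorem holds for the modulus of a functional. A non-zero $F\in X^*$ is a {\it modulus support functional} of a non-empty bounded closed convex set $K\subset X$ if $|F|$ attains its supremum on $K$. In a real space such functionals are always norm-dense in $X^*$ (Bishop and Phelps \cite{BP}). A complex space in which they are dense for every $K$ is said to have the {\it attainable approximation property}, or AAP \cite{Lom2}. Phelps \cite{Ph} asked whether all complex spaces have it. Counterexamples are the predual of $H^\infty$ (Lomonosov \cite{Lom1}), the preduals of uniform non-selfadjoint dual operator algebras (Lomonosov \cite{Lom2}) and, very recently, $c_0$ (Luo \cite{Luo}, answering a question from \cite{DGZ}; see also \cite{KLMW,GK}). These examples depend on a multiplication in the dual space or on the coordinates of $c_0$. To our knowledge, the general problem has remained open even for $L^1[0,1]$, a case singled out by Golinskii and Kadets \cite{GK}.

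The known sufficient condition is the Radon--Nikod\'ym property (RNP). Recall that a bounded closed convex set $D\subset X$ has the RNP if every bounded operator $S:L^1[0,1]\to X$ which sends probability densities into $D$ is {\it representable}, that is, $Sf=\int fg\,dt$ for a bounded strongly measurable function $g$. This is equivalent to the dentability of all non-empty subsets of $D$ (see \cite{Bgn}). A space has the RNP if its unit ball has it. The implication RNP $\Rightarrow$ AAP (see also \cite{Sad}) is a consequence of the following result of Bourgain \cite{Bou}.

\begin{theorem}\label{Bourgain}
Let $D\subset X$ be a non-empty bounded closed convex set with the RNP. Then the functionals $F$ which strongly expose $D$ are norm-dense in $X^*$. Here $F$ strongly exposes $D$ if every sequence $x_n\in D$ with $\re F(x_n)\to\sup_D\re F$ converges in norm.
\end{theorem}

Bourgain also characterized the RNP by the density of the {\it operators} that attain their maximal norm on absolutely convex sets. This says nothing about the AAP, since on an absolutely convex set the modulus support functionals are always dense. We prove that the AAP is nevertheless equivalent to the RNP. Moreover, in every complex space without the RNP, separable or not, we construct a convex body with no modulus support functionals at all. In a separable space the body can be taken symmetric and as close to the unit ball as we wish.

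One step of our argument parallels the proof of an invariant subspace theorem by Lomonosov and Shulman \cite{LS}. They let a group of exponentials act on a convex set. At a support point, the supporting functional has an extremum along each orbit, so its derivative vanishes, and this gives an exact orthogonality relation. We use an elementary relation of this kind to exclude support points. Our set is glued from pieces labelled by a real parameter, and the group $\{e^{i\theta}\}$ acts on each piece. At a modulus support point the orthogonality relation determines the value of the parameter. We arrange that a single value of the parameter corresponds to a vector outside the space. The following theorem makes this possible. Integrals of $\ell^\infty$-valued functions are always taken coordinatewise.

\begin{theorem}\label{Rep}
Let $Z\subset W$ be separable closed subspaces of the complex space $\ell^\infty$, let $D\subset Z$ be a bounded closed absolutely convex set without the RNP, and let $0<\varepsilon<1$. Then there are a number $r>0$, a Borel probability measure $\mu$ on the Cantor set $\Delta\subset[0,1]$ and a bounded map $\pi:\Delta\to\ell^\infty$ with continuous coordinates, such that
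\begin{equation}\label{far}
\dist(\pi(t),W)\ge r \quad\text{for all } t\in\Delta
\end{equation}
and
\begin{equation}\label{onto}
(1-\varepsilon)D\subset D_U\subset D,
\end{equation}
where $Uf=\int f\pi\,d\mu$ for $f\in L^1(\mu)$, and $D_U$ is the norm-closure of $\{Uf:\|f\|_1\le1\}$.
\end{theorem}

The use of a non-representable operator to produce a weak$^*$ compact set far from the space is not new. It goes back to work of Bourgain and Stegall on extreme points in the bidual; see Schachermayer, Sersouri and Werner \cite{SSW}, and also \cite{AGGRR}. Since we need (\ref{far}) and (\ref{onto}) simultaneously, a full proof of Theorem \ref{Rep} is given in the last section.

\section{Main results}

From now on $X$ is a non-zero complex Banach space, $B_X$ is its closed unit ball, and functionals are complex-linear.

Call $F\in X^*$ {\it sharp} on a bounded set $K$ if the compact set $\overline{F(K)}\subset\mathbb C$ has only one point $\omega$ with maximal real part. Call a sequence $y_n\in K$ {\it maximizing} if $\re F(y_n)\to\sup_K\re F$. If $F$ is sharp then, by compactness, $F(y_n)\to\omega$ for every maximizing sequence. We say that $F$ {\it sharply supports} $K$ at $x\in K$ if it is sharp on $K$ and $\re F(x)=\sup_K\re F$.

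Suppose that $|F|$ attains its supremum on $K$ at $x$. After multiplying $F$ by a unimodular constant we have $F(x)\ge0$, and $\overline{F(K)}$ lies in the disc $|z|\le F(x)$. So $F$ sharply supports $K$ at $x$. It is therefore enough to construct sets without sharply supporting functionals.

Let $Z$ be a separable closed subspace of $X$. We identify it isometrically with a subspace of $\ell^\infty$, so that coordinatewise convergence makes sense in $Z$. (Functionals need not be continuous for this convergence.) Given $W$, $D$ and $\varepsilon$ as in Theorem \ref{Rep}, take $r,\mu,\pi,U$ from that theorem. Choose a dense sequence $(e_k)_{k\ge1}$ in $D_U$ and put
$$u_k=\varepsilon2^{-k-1}e_k,\qquad Q=\overline{\conv}\{\pm u_k:k\ge1\},\qquad L=\Big\{\sum_{k\ge1}ic_ku_k:\ -1\le c_k\le1\Big\}.$$
The sets $Q$ and $L$ are norm-compact, convex and symmetric, and both lie in $\frac\varepsilon2D_U$.

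A pair $(p,f)$ of functions in $L^1(\mu)$ is {\it admissible} if $|f|\le p$ and $\int p\,d\mu=1$. Write $\tau(p)=\int tp(t)\,d\mu(t)$ and define
\begin{equation}\label{C}
C=\{Uf+\tau(p)q+l:\ (p,f)\text{ is admissible},\ q\in Q,\ l\in L\}\subset Z.
\end{equation}
Clearly $C=-C$. The set $C$ is convex, because the admissible pairs form a convex set and $aQ+bQ=(a+b)Q$ for $a,b\ge0$. Every $f$ with $\|f\|_1\le1$ belongs to an admissible pair, with $p=|f|+1-\|f\|_1$. Since also $0\le\tau(p)\le1$, we have
\begin{equation}\label{size}
D_U\subset\overline C\subset(1+\varepsilon)D_U.
\end{equation}

\begin{lemma}\label{key}
Suppose that $F\in X^*$ is sharp on $C$ and $N=\sup_{D_U}|F|>0$. Then every maximizing sequence in $C$ has a subsequence of the form $g_n+v_n$, with $g_n,v_n\in Z$, such that

{\rm (a)} $v_n$ converges in norm;

{\rm (b)} $g_n\to\zeta\pi(s)$ coordinatewise, for some $\zeta\in\mathbb C$ and $s\in\Delta$;

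{\rm (c)} $\liminf\re F(g_n)\ge N/2$.
\end{lemma}
\begin{proof}
Put $\rho=\max_Q\re F=\sup_k|\re F(u_k)|$. As $D_U$ is absolutely convex, $\sup_k\re F(e_k)=N$. Hence $0<\rho\le N/2$. Since $u_k\to0$, there are an index $j$ and a vector $u=\pm u_j$ with
$$F(u)=\rho+i\beta,\qquad\beta\in\mathbb R.$$
Consider the real-linear function
$$\Phi(p,f)=\re F(Uf)+\rho\tau(p),$$
and let $m$ be its supremum over the admissible pairs. Then $m\ge N$ and $\sup_C\re F=m+\max_L\re F$. A sequence of admissible pairs $(p_n,f_n)$ will be called {\it extremal} if $\Phi(p_n,f_n)\to m$.

The rotations $(p,f)\mapsto(p,e^{i\theta}f)$ preserve admissibility. Maximizing $\Phi$ along an orbit gives $|F(Uf)|+\rho\tau(p)\le m$, that is, $|F(Uf)|-\re F(Uf)\le m-\Phi(p,f)$. Multiplying by $|F(Uf)|+\re F(Uf)\in[0,2N]$, we obtain
\begin{equation}\label{orth}
(\im F(Uf))^2\le2N\,(m-\Phi(p,f)).
\end{equation}
This is the quantitative form of the vanishing of the derivative along an orbit.

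Let $(p_n,f_n)$ be any extremal sequence, and let $l$ be any point at which $\re F$ attains its maximum on $L$. The sequence $Uf_n+\tau(p_n)u+l$ is maximizing in $C$. So the values of $F$ on it converge to the unique point $\omega\in\overline{F(C)}$ with maximal real part. Taking imaginary parts and using (\ref{orth}), we get
\begin{equation}\label{pin}
\beta\tau(p_n)+\im F(l)\to\im\omega.
\end{equation}

We claim that $\beta\ne0$. If $\beta=0$, then by (\ref{pin}) the number $\im F(l)$ is the same for all maximum points $l$. But in this case $F(iu_j)=\pm i\rho$, so changing the coefficient $c_j$ in the expansion of $l$ preserves $\re F(l)$ and changes $\im F(l)$. This proves the claim. Fixing one maximum point $l$, we conclude that
\begin{equation}\label{mean}
\tau(p_n)\to s:=\frac{\im\omega-\im F(l)}{\beta}\quad\text{for every extremal sequence }(p_n,f_n).
\end{equation}

Next we show that, for every extremal sequence, the measures $p_n\mu$ concentrate at $s$. Fix $\delta>0$, let $\chi$ be the indicator of one of the half-lines $(s+\delta,\infty)$, $(-\infty,s-\delta)$, and put $\alpha_n=\int\chi p_n\,d\mu$. By homogeneity, $\Phi(p,f)\le m\int p\,d\mu$ whenever $|f|\le p$. Applying this to $(\chi p_n,\chi f_n)$ and to $((1-\chi)p_n,(1-\chi)f_n)$, we find that
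$$0\le m\alpha_n-\Phi(\chi p_n,\chi f_n)\le m-\Phi(p_n,f_n)\to0.$$
If $\alpha_n$ were bounded away from zero along a subsequence, the pairs $\alpha_n^{-1}(\chi p_n,\chi f_n)$ would form an extremal sequence. This contradicts (\ref{mean}), because $|\tau(\alpha_n^{-1}\chi p_n)-s|\ge\delta$. Thus $\int_{|t-s|>\delta}p_n\,d\mu\to0$ for each $\delta>0$. In particular $s\in\Delta$. Each coordinate $\pi_k$ of $\pi$ is continuous, so
\begin{equation}\label{conc}
\Big|\int f_n\pi_k\,d\mu-\pi_k(s)\int f_n\,d\mu\Big|\le\int|\pi_k-\pi_k(s)|\,p_n\,d\mu\to0.
\end{equation}

Now take a maximizing sequence $Uf_n+\tau(p_n)q_n+l_n$ in $C$. The value of $\re F$ on its $n$-th term is at most $\Phi(p_n,f_n)+\max_L\re F$, so $(p_n,f_n)$ is extremal. Put $g_n=Uf_n$ and $v_n=\tau(p_n)q_n+l_n$. The vectors $v_n$ lie in the compact set $Q+L$. Passing to a subsequence, we may assume that they converge and that $\int f_n\,d\mu\to\zeta$. This gives (a), and (b) follows from (\ref{conc}). Finally $\re F(g_n)\ge\Phi(p_n,f_n)-\rho\to m-\rho\ge N/2$, which is (c).
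\end{proof}

\begin{theorem}\label{sep}
Let $D\subset X$ be a separable bounded closed absolutely convex set without the RNP, and let $0<\varepsilon<1$. Then there is a closed convex set $K=-K$ with $(1-\varepsilon)D\subset K\subset D$, such that every functional which sharply supports $K$ vanishes on $D$. In particular, all modulus support functionals of $K$ vanish on $D$.
\end{theorem}
\begin{proof}
Let $Z=W$ be the closed linear span of $D$, and construct the set (\ref{C}) with $\varepsilon/2$ in place of $\varepsilon$. By (\ref{onto}) and (\ref{size}), the set $K=(1+\varepsilon/2)^{-1}\overline C$ lies between $(1-\varepsilon)D$ and $D$.

Suppose that $F$ does not vanish on $D$ and sharply supports $\overline C$ at $x$. Then $N>0$ by (\ref{onto}). Apply Lemma \ref{key} to a sequence in $C$ converging to $x$. By (a), the vectors $g_n$ converge in norm to some $g\in Z$. By (b), $g=\zeta\pi(s)$. Since $\pi(s)\notin Z$, we must have $\zeta=0$. So $g=0$, contrary to (c).
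\end{proof}

\medskip

If $X$ is separable, one can take $D=B_X$. In a non-separable space we also have to exclude the functionals which vanish on $Z$. This is done by adding one more summand to $C$.

\begin{theorem}\label{main}
Every complex Banach space $X$ without the RNP contains a bounded closed convex set $K$ with non-empty interior which is not sharply supported by any non-zero functional. In particular, $K$ has no modulus support functionals.
\end{theorem}
\begin{proof}
Let $Z$ be the closure of the range of a non-representable operator $L^1[0,1]\to X$. It is separable and fails the RNP. As above, we also regard it as a subspace of $\ell^\infty$.

There is a bounded sequence $(z_k)_{k\ge1}$ in $Z$ which converges coordinatewise to some $w\in\ell^\infty\setminus Z$. Indeed, apply Theorem \ref{Rep} with $W=Z$ and $D=B_Z$, and take the $\mu$-averages of $\pi$ over shrinking neighborhoods of a point in the support of $\mu$. Rescale the sequence so that $\dist(w,Z)=4$, and put $R=\sup_k\|z_k\|$. Then $\|w\|\le R$.

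Now apply Theorem \ref{Rep} again, with $W=Z+\mathbb Cw$, $D=B_Z$ and $\varepsilon=1/2$. From here on $r$, $\pi$, $U$ and the set $C$ of (\ref{C}) refer to this second application. We have $\frac12B_Z\subset D_U$ and $C\subset\frac32B_Z$. Put $P=\sup_t\|\pi(t)\|$ and choose $\kappa>0$ with
\begin{equation}\label{kappa}
3\kappa\,(1+P/r)(1+R/2)<1/4.
\end{equation}
Define
$$M=\conv\bigcup_{k\ge1}\big(z_k+\kappa(1-2^{-k})B_X\big),\qquad K=\overline{C+M}.$$
The set $K$ is bounded, closed and convex, and has non-empty interior.

Suppose that $F\ne0$ sharply supports $K$ at $x$. Write $x=\lim(y_n+a_n+b_n)$, where $y_n\in C$, $a_n+b_n\in M$,
$$a_n=\sum_k\lambda_{nk}z_k,\qquad\|b_n\|\le\kappa\sum_k\lambda_{nk}(1-2^{-k}),$$
and $(\lambda_{nk})_k$ is a finitely supported probability vector for each $n$. Passing to a subsequence, we may assume that $\lambda_{nk}\to\lambda_k$ for each $k$, and that $y_n$ converges coordinatewise to some $y\in\ell^\infty$ with $\|y\|\le3/2$. Put $\lambda=1-\sum_k\lambda_k\in[0,1]$ and $a=\sum_k\lambda_kz_k\in Z$. Then
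\begin{equation}\label{an}
a_n\to a+\lambda w\ \text{ coordinatewise},\qquad\limsup\|a_n-a\|\le R\lambda.
\end{equation}
The first relation holds because $a_n-w=\sum_k\lambda_{nk}(z_k-w)$ and each coordinate of $z_k-w$ tends to zero. The second holds because $\sum_k|\lambda_{nk}-\lambda_k|=\lambda+2\sum_k(\lambda_k-\lambda_{nk})_+\to\lambda$.

The vectors $h_n=y_n+a_n$ lie in $Z$, and $\limsup\|h_n-x\|\le\kappa$. Dropping finitely many terms, we have $\|h_n-h_{n'}\|\le3\kappa$ for all $n,n'$. Hence their coordinatewise limit $h=y+a+\lambda w$ satisfies, in $\ell^\infty$,
\begin{equation}\label{h}
\dist(h,Z)\le\|h_n-h\|\le3\kappa\quad\text{for all } n.
\end{equation}

Assume first that $F|_Z=0$. Then $\sup_K\re F=\kappa\|F\|$, so $\re F(b_n)\to\kappa\|F\|$. This forces $\sum_k\lambda_{nk}2^{-k}\to0$. Thus all $\lambda_k$ vanish and $h=y+w$. By (\ref{h}) and (\ref{kappa}),
$$4=\dist(w,Z)\le\|y\|+3\kappa<2,$$
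which is absurd.

So $F|_Z\ne0$, and $N=\sup_{D_U}|F|\ge\frac12\|F|_Z\|>0$. Since $\overline{F(K)}=\overline{F(C)}+\overline{F(M)}$, the functional $F$ is sharp on $C$ and the sequence $y_n$ is maximizing in $C$. By Lemma \ref{key} we may assume that $y_n=g_n+v_n$, where $v_n\to v\in Z$ in norm, $g_n\to\zeta\pi(s)$ coordinatewise, and
\begin{equation}\label{large}
\liminf\|g_n\|\ge1/4.
\end{equation}
Now $h=\zeta\pi(s)+\lambda w+v+a$, so (\ref{far}) and (\ref{h}) give
$$r|\zeta|\le\dist(h,W)\le3\kappa,\qquad4\lambda=\dist(\lambda w,Z)\le3\kappa+P|\zeta|\le3\kappa(1+P/r).$$
On the other hand,
$$g_n=(h_n-h)+\zeta\pi(s)+\lambda w+(a-a_n)+(v-v_n).$$
By (\ref{an}) and (\ref{h}) it follows that
$$\limsup\|g_n\|\le3\kappa+P|\zeta|+2R\lambda\le3\kappa(1+P/r)(1+R/2).$$
In view of (\ref{kappa}), this contradicts (\ref{large}).
\end{proof}

\begin{corollary}\label{char}
For a non-zero complex Banach space $X$ the following conditions are equivalent:

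{\rm (i)} $X$ has the RNP;

{\rm (ii)} $X$ has the AAP;

{\rm (iii)} every bounded closed convex subset of $X$ with non-empty interior has at least one modulus support functional.
\end{corollary}
\begin{proof}
The implication (ii) $\Rightarrow$ (iii) is trivial, and (iii) $\Rightarrow$ (i) is Theorem \ref{main}. We recall the known argument for (i) $\Rightarrow$ (ii). Let $D$ be the closed absolutely convex hull of a non-empty bounded closed convex set $K$. By Theorem \ref{Bourgain}, the non-zero functionals $F$ which strongly expose $D$ are dense. For such $F$ choose $x_n\in K$ and a convergent sequence of unimodular numbers $\zeta_n$ with $F(\zeta_nx_n)\to\sup_K|F|=\sup_D\re F$. Then $\zeta_nx_n$ converges. Hence so does $x_n$, and $|F|$ attains its supremum on $K$ at the limit.
\end{proof}

\medskip

There is also a version for individual sets.

\begin{corollary}\label{local}
A bounded closed absolutely convex set $D\subset X$ has the RNP if and only if the modulus support functionals of each non-empty closed convex subset of $D$ are dense in $X^*$.
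\end{corollary}
\begin{proof}
Closed convex subsets of $D$ inherit the RNP, so necessity follows from the preceding argument. If $D$ fails the RNP, let $Z$ be the closure of the range of a non-representable operator which sends probability densities into $D$. Theorem \ref{sep}, applied to $D\cap Z$, gives a closed convex subset of $D$ whose modulus support functionals lie in a proper closed subspace of $X^*$.
\end{proof}

\medskip

Our sets also exclude the attainment of norms and distances.

\begin{corollary}\label{semi}
Let $K$ be the set from Theorem \ref{main}. If $q$ is a non-zero continuous seminorm on the complex space $X$ and $z\in X$, then the function $q(x-z)$ does not attain its supremum on $K$. Thus no non-zero bounded operator from $X$ to a complex Banach space attains its maximal norm on $K$, and $K$ has no farthest points in any equivalent complex norm.
\end{corollary}
\begin{proof}
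The supremum is positive, since $K$ has interior points. If it is attained at $x$, the Hahn--Banach theorem gives $F\in X^*$ with $|F|\le q$ and $F(x-z)=q(x-z)$. Then $F\ne0$, and $F$ sharply supports $K-z$. Hence it sharply supports $K$, which is impossible.
\end{proof}

\medskip

The identity operator of $L^1[0,1]$ is not representable. So Theorem \ref{sep} settles the case left open in \cite{GK}:

\begin{corollary}\label{L1}
Let $B$ be the unit ball of the complex space $L^1[0,1]$ and let $0<\varepsilon<1$. There is a closed convex set $K=-K$ with $(1-\varepsilon)B\subset K\subset B$ which has no modulus support functionals.
\end{corollary}

Luo \cite{Luo} obtained a symmetric closed convex set without modulus support functionals which lies between $\frac12B_{c_0}$ and $\frac{\sqrt{13}}2B_{c_0}$. His proof uses the fact that a modulus support functional annihilates the direction of every segment of the set centred at the support point; the segments in our summand $L$ play a related part. Since $c_0$ fails the RNP, his theorem is the case $D=B_{c_0}$, $\varepsilon=1/2$ of Theorem \ref{sep}.

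\section{Proof of Theorem \ref{Rep}}

Let $S:L^1[0,1]\to Z$ be a non-representable operator which sends probability densities into $D$. Since $D$ is closed and absolutely convex, approximation by simple functions shows that $Sf\in\|f\|_1D$ for all $f$. Put $c=\sup_{d\in D}\|d\|$. The coordinates of $S$ are functionals on $L^1[0,1]$ of norm at most $c$. So $Sf=\int f\xi\,dt$, where $\xi:[0,1]\to\ell^\infty$ has Borel coordinates and $\|\xi(t)\|\le c$ for all $t$.

For each $w\in\ell^\infty$ the function $\|\xi(t)-w\|$ is Borel. As $Z$ is separable, so is $\dist(\xi(t),Z)$. If this distance vanished almost everywhere, then $\xi$ would coincide almost everywhere with a bounded strongly measurable $Z$-valued function, and $S$ would be representable. Therefore, for some $\delta>0$, the set
$$\Omega=\{t:\dist(\xi(t),Z)>2\delta\}$$
has positive measure. Let $\nu$ be the normalized Lebesgue measure on $\Omega$. Then
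\begin{equation}\label{avg}
\int_\Omega g\xi\,d\nu\in\|g\|_{L^1(\nu)}D\quad\text{for all } g\in L^1(\nu).
\end{equation}

For each $s\in\Omega$ the set $\{t\in\Omega:\|\xi(t)-\xi(s)\|\le2\delta\}$ is $\nu$-null. Otherwise the average of $\xi$ over it would, by (\ref{avg}), be a point of $Z$ within distance $2\delta$ of $\xi(s)$. For $w\in\ell^\infty$ let $|w|_N$ be the maximum of the moduli of the first $N$ coordinates of $w$. By Fubini's theorem, the numbers
$$\gamma_N=(\nu\times\nu)\{(s,t):|\xi(s)-\xi(t)|_N\le2\delta\}$$
decrease to zero. The Cartesian square of the set $\{t\in\Omega:|\xi(t)-w|_N<\delta\}$ is contained in the set defining $\gamma_N$. Hence
\begin{equation}\label{small}
\nu\{t:|\xi(t)-w|_N<\delta\}\le\sqrt{\gamma_N}\quad\text{for all } w\in\ell^\infty.
\end{equation}

Put $\alpha=\varepsilon/2$ and $r=\alpha\delta$. Choose a dense sequence $(w_n)_{n\ge1}$ in $W$ and integers $N_n$ with $\sqrt{\gamma_{N_n}}\le2^{-n-1}$. The set
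$$E=\{w\in\ell^\infty:\ \|w\|\le c,\ |w-w_n|_{N_n}\ge r\text{ for all } n\}$$
is compact and metrizable in the topology of coordinatewise convergence. Each of its points is at distance at least $r$ from $W$.

Let $(d_k)_{k\ge1}$ be dense in $D$, and put
$$\eta_k(t)=(1-\alpha)d_k+\alpha\xi(t),\qquad\Omega_k=\{t\in\Omega:\eta_k(t)\in E\}.$$
We have $\|\eta_k(t)\|\le c$. By (\ref{small}), applied to $w=\alpha^{-1}(w_n-(1-\alpha)d_k)$, the inequality $|\eta_k(t)-w_n|_{N_n}<r$ holds only on a set of measure at most $2^{-n-1}$. Consequently $\nu(\Omega_k)\ge1/2$ for every $k$. In particular $E$ is not empty.

Every non-empty compact metrizable space is a continuous image of the Cantor set, so there is a continuous surjection $\pi:\Delta\to E$. It satisfies (\ref{far}). Its right inverse $\sigma(w)=\min\pi^{-1}(w)$ is Borel, because the sets $\{\sigma\le t\}=\pi(\Delta\cap[0,t])$ are compact. Let $\mu_k$ be the image of the probability measure $\nu(\Omega_k)^{-1}\nu|_{\Omega_k}$ under the Borel map $\sigma\circ\eta_k:\Omega_k\to\Delta$. For $f\in L^1(\mu_k)$ we obtain from (\ref{avg}) that
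\begin{equation}\label{muk}
\int f\pi\,d\mu_k=\frac1{\nu(\Omega_k)}\int_{\Omega_k}(f\circ\sigma\circ\eta_k)\,\eta_k\,d\nu\ \in\ (1-\alpha)\Big(\int f\,d\mu_k\Big)d_k+\alpha\|f\|_{L^1(\mu_k)}D.
\end{equation}
The set on the right is contained in $\|f\|_{L^1(\mu_k)}D$.

Finally put $\mu=\sum_{k\ge1}2^{-k}\mu_k$. For $f\in L^1(\mu)$ the series $Uf=\sum_k2^{-k}\int f\pi\,d\mu_k$ converges in norm, and by (\ref{muk}) its sum lies in $\|f\|_{L^1(\mu)}D$. Thus $D_U\subset D$. The density $f=d\mu_k/d\mu$ has norm one, and by (\ref{muk}) it satisfies
$$Uf=\int\pi\,d\mu_k\in(1-\alpha)d_k+\alpha D.$$
Since the $d_k$ are dense in $D$, it follows that $\sup_{D_U}|F|\ge(1-2\alpha)\sup_D|F|$ for all $F\in Z^*$. The set $D_U$ is closed and absolutely convex, so the Hahn--Banach theorem gives $(1-\varepsilon)D\subset D_U$. This proves (\ref{onto}). $~~\blacksquare$

\end{document}
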